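\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[lem]{Example}
\newtheorem{question}[lem]{Question}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\PR{\mathrm{P}_{\R}}
\def\NPR{\mathrm{NP}_{\R}}
\def\PHR{\mathrm{PH}_{\R}}
\def\VP{\mathrm{VP}}
\def\VNP{\mathrm{VNP}}
\def\CH{\mathsf{CH}}
\def\PP{\mathsf{PP}}
\def\Pb{\mathsf{P}}
\def\Ppoly{\mathsf{P}/\mathsf{poly}}
\def\cE{\mathcal{E}}
\def\Per{\mathrm{Per}}
\def\sgn{\operatorname{sgn}}
\def\Tr{\operatorname{Tr}}
\def\Oh{\mathcal{O}}

\title{Real Feasibility Is Easy If the Permanent Is}
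\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a Blum-Shub-Smale machine over the reals evaluates the permanent in polynomial time, then $\PR=\NPR$. Hence the conjecture $\PR\neq\NPR$ implies the constant-free form $\VP^0\neq\VNP^0$ of Valiant's conjecture. The proof is an algorithm that decides real feasibility, for arbitrary real data, by evaluating polynomially many polynomials whose coefficients are definable in the counting hierarchy. It relaxes equations by means of computable thresholds, as B\"urgisser, Cucker and Tonelli-Cueto do to compute homology.

The earlier transfer theorem over the reals assumed that all polynomials with coefficients computable in polynomial space are easy to evaluate.
\end{abstract}

\section{Introduction}

This paper carries an idea from the numerical computation of homology over to structural complexity. In~\cite{BCT}, B\"urgisser, Cucker and Tonelli-Cueto replace an arbitrary semialgebraic set by a compact one. Following Gabrielov and Vorobjov~\cite{GV}, they relax equations and strengthen strict inequalities by means of thresholds. Their observation is that these thresholds need not be infinitesimal. The topology can change only when the relaxed system degenerates, so every choice short of the first degeneration is valid, and a condition number tells how far one may go.

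We use this principle to compare the two main conjectures of algebraic complexity theory. The first, due to Blum, Shub and Smale~\cite{BSS}, is that $\PR\neq\NPR$: the existence of a real zero of a real quartic cannot be decided with polynomially many arithmetic operations and comparisons. The second, due to Valiant~\cite{Va1}, is that the permanent is hard to evaluate.

Over the complex numbers the comparison was made recently. Building on work of Andrews, Garg and Schost~\cite{AGS}, B\"urgisser~\cite{B26} proved that the intractability of Hilbert's Nullstellensatz implies the hardness of the permanent. He singled out the extension of these ideas to computations with real numbers as the most exciting open question, and asked whether the existential theory of the reals lies in the counting hierarchy. The latter question concerns integer data and Turing machines. It has been answered affirmatively by Meiburg~\cite{Me} and in~\cite{OA}. For real data, the best transfer theorem we know of is that of Koiran and Perifel~\cite{KP09}. It obtains $\PR=\NPR$ (and more) if all of the class $\mathrm{VPSPACE}$ is easy to evaluate. This class contains the permanent and is believed to be far larger than $\VNP$. Our goal is to show that the permanent suffices.

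We now fix notation. A {\em real machine} is a machine over $\R$ in the sense of~\cite{BSS,BCSS}. It may contain finitely many real constants, and it is {\em constant-free} if these are $0$ and $1$. We write $\PR$, $\NPR$ and $\PHR$ for polynomial time, nondeterministic polynomial time and the polynomial hierarchy over $\R$, and we add a superscript $0$ for the constant-free classes. For an integer polynomial $f$, we denote by $\tau(f)$ the least size of a {\em constant-free circuit} for $f$, that is, a circuit computing $f$ from $1$ and the variables with the operations $+,-,\times$. The permanents $\Per_n$ of generic $n\times n$ matrices form a family in the nonuniform class $\VNP^0$, and $\tau$ is polynomially bounded on every family in $\VP^0$ (see~\cite{B09}). Our main result is the following.

\begin{theo}\label{thm:main}
\begin{description}
\item[(i)] If a real machine evaluates the permanent of real matrices in polynomial time, then $\PR=\NPR=\PHR$. In particular, $\PR\neq\NPR$ implies that $\tau(\Per_n)$ is not polynomially bounded, and hence that $\VP^0\neq\VNP^0$.
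\item[(ii)] If a Turing machine produces constant-free circuits for $\Per_n$ in time $n^{\Oh(1)}$, then $\PR^0=\NPR^0=\PHR^0$.
\item[(iii)] Assume the generalized Riemann hypothesis. If $\VP=\VNP$ over $\C$, then every problem in $\PHR$ is decided in polynomial time by a real machine with polynomially many real numbers as advice.
\end{description}
\end{theo}

Our algorithm uses the permanent already to find its thresholds. A second, much simpler, result indicates that some such help is needed. The $\tau$-conjecture of Shub and Smale~\cite{SS} asserts that a nonzero $f\in\Z[Y]$ has at most $(1+\tau(f))^{\Oh(1)}$ integer roots. We call a problem $S\subseteq\bigsqcup_m\R^m$ {\em closed} if every $S\cap\R^m$ is closed.

\begin{theo}\label{thm:closed}
If the $\tau$-conjecture holds, then no closed problem is $\NPR$-hard under polynomial time many-one reductions. In particular, $\PR\neq\NPR$.
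\end{theo}

Some comments are in order.
\begin{description}
\item[(i)] Theorem~\ref{thm:main} comes from an unconditional statement, Theorem~\ref{thm:exists} below.
\item[(ii)] The difficulty with real data is the lack of a priori bounds. For integer data, the sizes and the separations of all relevant algebraic numbers are controlled by the length of the input. For real data they are arbitrary, and the running time may not depend on them.
\item[(iii)] B\"urgisser~\cite{B09} showed that the $\tau$-conjecture implies the hardness of the permanent. Our two theorems place $\PR\neq\NPR$ between these statements.
\item[(iv)] Whether the compact version of $\NPR$ contains an $\NPR$-complete problem is a long-standing question, recalled in~\cite[\S1.2]{BZ}. The standard candidate is the existence of a nontrivial real zero of a quartic form. Theorem~\ref{thm:closed} gives a conditional negative answer. An unconditional one would prove $\PR\neq\NPR$.
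\end{description}

\noindent{\bf Structure of the paper.}\quad
Section~\ref{sec:overview} presents the ingredients of the algorithm, assembles them, and derives Theorem~\ref{thm:main}. The ingredients are proved in Sections~\ref{sec:explicit} to~\ref{sec:finger}. Section~\ref{sec:closed} proves Theorem~\ref{thm:closed}, and Section~\ref{sec:conclusion} discusses what remains open.

\section{Overview of the Algorithm}\label{sec:overview}

\subsection{Explicit polynomials}

The counting hierarchy $\CH$ is the union of the Boolean classes $\PP,\ \PP^{\PP},\ldots$ It is closed under polynomially bounded Boolean quantifiers. If $\PP\subseteq\Ppoly$ then $\CH\subseteq\Ppoly$, and if $\PP=\Pb$ then $\CH=\Pb$ (see~\cite[\S2]{B09}). The following notion comes from~\cite{B09,KP11}.

\begin{defi}
A family $(f_w)$ of integer polynomials, indexed by binary strings, is {\em explicit} if, for some polynomial $\ell=\ell(|w|)$, the following holds.
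\begin{enumerate}
\item The number of variables of $f_w$ is at most $\ell$ and is computable in polynomial time. The degree of $f_w$ is less than $2^\ell$, and its coefficients have absolute value less than $2^{2^\ell}$.
\item The sign and the $i$th bit of the coefficient of $X^\alpha$ in $f_w$ can be decided in $\CH$ from $(w,\alpha,i)$, with $\alpha$ and $i$ written in binary.
\end{enumerate}
\end{defi}

Indices may be tuples, and we often omit them and speak of an explicit polynomial. An {\em exponential} number is one bounded by $2^{|w|^{\Oh(1)}}$. Degree bounds and ranges of indices are always taken to be exponential and computable from $w$ in polynomial time. Explicit families without variables are {\em explicit integers}. Those with values in $\{0,1\}$ are exactly the languages in $\CH$.

\begin{prop}\label{prop:closure}
Explicit families are closed under sums and products of exponentially many terms, extraction of coefficients with respect to some of the variables, substitution, differentiation, and exact division by nonzero explicit integers.
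\end{prop}

\begin{prop}\label{prop:norm}
Let $g_1,\ldots,g_n,h\in\Z[b,x_1,\ldots,x_n]$ be explicit, where $b$ is a tuple of parameters, and let $m\geq2$ satisfy $\deg_xg_i<m$ for all $i$. There is an explicit $\chi\in\Z[b,T]$ such that, for all complex values of $b$,
\[
 \chi(b,T)=\prod_z\big(T-h(b,z)\big),
\]
where $z$ runs over the $m^n$ solutions, counted with multiplicity, of the system $x_i^m=g_i(b,x)$, $1\leq i\leq n$.
\end{prop}

In particular, the product of an explicit polynomial over the roots of an explicit monic polynomial is explicit.

An {\em oracle machine} is a constant-free real machine which, for one fixed explicit family, can obtain the value $f_w(x)$ in one step from $w$ and a real point $x$. Finitely many explicit families can be merged into one, so such a machine may also query languages in $\CH$. We denote by $\cE$ the class of problems decided by oracle machines in polynomial time. For a problem $S$ and a polynomial $m$, we write $\exists S$ for the problem whose members of size $N$ are the $a\in\R^N$ with $(a,y)\in S$ for some $y\in\R^{m(N)}$.

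\begin{theo}[Elimination Theorem]\label{thm:exists}
If $S\in\cE$ then $\exists S\in\cE$. Consequently $\PHR^0\subseteq\cE$.
\end{theo}

The link with the permanent is given by the next two results. The first is an argument from~\cite{B09,KP11}.

\begin{prop}\label{prop:eval}
Assume $\CH\subseteq\Ppoly$. For every explicit family there is a constant-free real machine which, with polynomially many bits of advice, maps $(w,x)$ in polynomial time to a real matrix with permanent $f_w(x)$. If $\CH=\Pb$, no advice is needed.
\end{prop}

\begin{prop}\label{prop:collapse}
If a real machine evaluates the permanent in polynomial time, then $\CH\subseteq\Ppoly$.
\end{prop}

The proof of Theorem~\ref{thm:exists} starts from a normal form.

\begin{lem}\label{lem:normal}
For every $S\in\cE$ there is an explicit family $F(a,x)$, indexed by $N$ in unary and nonnegative at all real points, such that $a\in\R^N$ belongs to $\exists S$ if and only if $F(a,\cdot)$ has a real zero.
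\end{lem}

The four propositions and the lemma are proved in Section~\ref{sec:explicit}.

\subsection{Relaxation with computable thresholds}\label{sec:relax}

The thresholds in~\cite{BCT} are governed by a condition number, which is infinite for ill-posed data. We must handle all data, and so we locate the first degeneration with a root bound instead.

\begin{lem}\label{lem:bound}
Let $h(b,X)$ be explicit. Given the index of $h$ and a real point $b$ with $h(b,\cdot)\neq0$, an oracle machine computes in polynomial time numbers $0<\rho_-<\rho_+$ such that $\rho_-<|z|<\rho_+$ for all nonzero complex roots $z$ of $h(b,\cdot)$.
\end{lem}

Let $F(a,x_1,\ldots,x_n)$, with $n\geq1$, be explicit and nonnegative at all real points. Fix an even $d\geq4$ exceeding $\deg F$. As in the critical point method (see~\cite{BPR}), consider
\[
 G_U(x):=d\,U F(a,x)+\sum_{i=1}^n\big(x_i^d-d\,2^{i(d-1)}x_i\big).
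\]
For positive $u$ and $R$, the lax inequality $G_u\leq R$ is our relaxation of the equation $F=0$. The threshold $R$ confines $x$ to a compact set, and the threshold $u$ forces $F$ to be small there.

The complex critical points of $G_U$ are the solutions of
\begin{equation}\label{eq:crit}
 x_i^{d-1}=2^{i(d-1)}-U\,\partial_{x_i}F(a,x),\qquad 1\leq i\leq n.
\end{equation}
By Proposition~\ref{prop:norm}, the polynomial $P(a,U,T):=\prod_z(T-G_U(z))$ of critical values is explicit, and so is its discriminant $\Delta(a,U)$ with respect to $T$. We put
\[
 p(a,U,R,E,t):=P(a,U,R-t^2)^2-E .
\]
This polynomial is monic in $t$, of degree $D:=4(d-1)^n$.

For any monic polynomial $p$ of degree $D$ in $t$ we write $c_k:=\frac1{k!}\partial_t^kp$. We say that $p$ is {\em regular} if $c_k(z)\neq0$ for all its complex roots $z$ and all $1\leq k\leq D$. For our $p$, regularity is the nonvanishing of the explicit polynomial
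\[
 \Gamma(a,U,R,E):=\prod_{p(z)=0}\ \prod_{k=1}^Dc_k(z).
\]

\begin{defi}
Let $a$ be a real point, and let $\Lambda\in\R[T]$ be the leading coefficient of $P(a,U,T)$ as a polynomial in $U$. Positive reals $R,u,\varepsilon$ are {\em admissible thresholds} for $a$ if
\begin{description}
\item[(T1)] $R$ exceeds the moduli of the roots of $\Lambda$,
\item[(T2)] $u$ exceeds the moduli of the roots of $P(a,U,R)\,\Delta(a,U)\in\R[U]$,
\item[(T3)] $\varepsilon$ is smaller than the moduli of the nonzero roots of $\Gamma(a,u,R,E)\in\R[E]$.
\end{description}
\end{defi}

\begin{theo}[Relaxation Theorem]\label{thm:relax}
For every real $a$, admissible thresholds exist and an oracle machine computes some in polynomial time. For any admissible thresholds, the polynomial $p(a,u,R,\varepsilon,\cdot)$ is regular, and it has a real root if and only if $F(a,\cdot)$ has a real zero.
\end{theo}

Lemma~\ref{lem:bound} and Theorem~\ref{thm:relax} are proved in Section~\ref{sec:thresholds}.

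\subsection{Counting real roots with explicit signs}

Classically, the number of real roots is read from the signs of subresultants. These are determinants of exponential size, and we do not know them to be explicit. The next theorem provides a substitute, and it is the core of the paper.

\begin{theo}[Sign Theorem]\label{thm:sign}
Let $(p_w(b,t))$ be an explicit family, monic of degree $D\geq2$ in $t$. There is an explicit family $(g_{w,i}(b))$, where $0\leq i<L$ and $L$ is exponential, with the following properties.
\begin{description}
\item[(1)] For real $b$ such that $p_w(b,\cdot)$ is regular, the number of real roots of $p_w(b,\cdot)$ depends only on $w$ and on the vector $(\sgn g_{w,i}(b))_{i<L}$.
\item[(2)] Suppose that one such point $b_w$ is given for each $w$, and that the integers $\sgn g_{w,i}(b_w)$ are explicit. Then $\{w\mid p_w(b_w,\cdot)\text{ has a real root}\}$ belongs to $\CH$.
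\end{description}
\end{theo}

We prove it in Section~\ref{sec:sign}. The idea is to attach to each root $z$ the phase of a random product of the numbers $c_k(z)^2$. This phase is $1$ at a real root, and it nearly averages to zero at every other root, however close that root is to the real axis.

\begin{exam}
Let $p=t^2-a$ with $a\neq0$. At both roots, $c_1^2=4a$. The phases of $c_1^{2e}$ add up to $2\sgn(a)^e$. The average over $e\in\{0,1\}$ is $2$ if $a>0$ and $0$ if $a<0$. The size of $a$ plays no role.
\end{exam}

For Boolean inputs the last two theorems give the following.

\begin{prop}\label{prop:boolean}
If $S\in\cE$, then the set of binary strings in $\exists S$ belongs to $\CH$.
\end{prop}

For machines without an oracle this is the theorem of~\cite{Me,OA}. We need it with an oracle, and we derive that version in~\S\ref{sec:boolean}.

\subsection{Fingerprints}

A machine cannot read exponentially many signs. But only exponentially many sign vectors occur, so polynomially many bits are enough to name one. Grigoriev~\cite{Gr} showed that the signs of suitable products provide these bits. As in~\cite{FK,KP09}, we use them to turn the real input into a Boolean one.

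\begin{prop}\label{prop:finger}
Let $S\in\cE$. An oracle machine computes in polynomial time, from $a\in\R^N$, a binary string $\varphi(a)$ with the following property. If $a,a'\in\R^N$ and $\varphi(a)=\varphi(a')$, then $a\in\exists S$ if and only if $a'\in\exists S$.
\end{prop}

We call $\varphi(a)$ the {\em fingerprint} of $a$. It is constructed in~\S\ref{sec:construct}.

\subsection{The algorithm}

For $S\in\cE$, let $K$ be the language of all pairs $(1^N,\varphi(a'))$ with $a'\in\R^N\cap\exists S$. The algorithm for $\exists S$ is as follows.

\begin{center}
\fbox{\begin{minipage}{0.86\textwidth}
{\bf Algorithm} {\sc Feasibility}\\[2pt]
{\bf Input:} $a\in\R^N$
\begin{enumerate}\itemsep0pt
\item compute admissible thresholds $R,u,\varepsilon$ for $a$
\item compute the fingerprint $\varphi(a)$ from $(a,u,R,\varepsilon)$
\item accept if and only if $(1^N,\varphi(a))\in K$
\end{enumerate}
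{\bf Postcondition:} the input is accepted if and only if $a\in\exists S$.
\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:exists}]
Proposition~\ref{prop:finger} shows that the algorithm is correct and that an oracle machine performs the first two steps in polynomial time. A pair $(1^N,s)$ lies in $K$ if and only if there are $a'\in\R^N$ and $y$ with $\varphi(a')=s$ and $(a',y)\in S$. The last two conditions define a problem in $\cE$. Hence $K\in\CH$ by Proposition~\ref{prop:boolean}, and the third step is one oracle query. This proves $\exists S\in\cE$. Since $\cE$ contains $\PR^0$ and is closed under complements, it contains $\PHR^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By treating machine constants as inputs, every problem in $\PHR$ can be written as $\{a\mid(a,c)\in S\}$, with $S\in\PHR^0$ and $c$ a fixed real tuple. By Theorem~\ref{thm:exists}, it is therefore enough in each case to evaluate explicit families with the stated resources.

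(i) By Propositions~\ref{prop:collapse} and~\ref{prop:eval}, every explicit family is evaluated in polynomial time by a real machine with polynomially many bits of advice. The advice strings for all sizes can be concatenated and stored as the ternary digits, all equal to $0$ or $1$, of one machine constant. The first $k$ digits are recovered in $\Oh(k)$ steps. Thus $\PHR=\PR$. If $\tau(\Per_n)$ is polynomially bounded, then circuits for all $\Per_n$ can be stored in the same way, and so the hypothesis of~(i) holds.

(ii) Evaluating the circuits modulo $2^{n^2}$ gives the permanent of a $0/1$ matrix in polynomial time. This problem is $\#\Pb$-complete~\cite{Va2}, so $\CH=\Pb$. Now apply Proposition~\ref{prop:eval} without advice.

(iii) The hypotheses imply $\PP\subseteq\Ppoly$~\cite[Ch.~4]{B00}, so Proposition~\ref{prop:eval} applies. We add to the advice the circuits for the permanent and the real and imaginary parts of their constants.
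\end{proof}

\section{Computing with explicit polynomials}\label{sec:explicit}

\subsection{Closure properties}

\begin{proof}[Proof of Proposition~\ref{prop:closure}]
Explicit integers are closed under sums and products of exponentially many terms, and under division with remainder. This is the theorem of Hesse, Allender and Barrington~\cite{HAB} on uniform threshold circuits, applied to inputs of exponential length; see~\cite[\S3]{B09} and~\cite{KP11}. It settles sums of polynomials and exact division. Extraction of coefficients is immediate.

For a product, choose a polynomial $\lambda=\lambda(|w|)$ such that, with $B:=2^{2^\lambda}$, the product has degree less than $2^\lambda$ and coefficients of absolute value less than $B/2$. Substitute $B^{2^{\lambda(j-1)}}$ for the $j$th variable. Each factor becomes an explicit integer, and hence so does the product. If there are $n$ variables, add $\sum_{i<2^{\lambda n}}(B/2)B^i$. The digits of the result in base $B$ are the desired coefficients increased by $B/2$.

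A substitution is a sum of products. The derivative $\frac1{k!}\partial_t^kf$ is the coefficient of $Y^k$ in $f(t+Y)$.
\end{proof}

The route to the next proof, through power sums and Newton's identities, is that of Andrews and Wigderson~\cite{AW}; see~\cite{AGS} for general resultants. The formula for the power sums is classical in the theory of residues (see~\cite{CDS}).

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
Put $f_i:=x_i^m-g_i$. For a degree order these polynomials are monic with pairwise coprime leading monomials. So $\Z[b,x]/(f_1,\ldots,f_n)$ is free of rank $r:=m^n$ over $\Z[b]$. Let $\chi$ be the characteristic polynomial of multiplication by $h$. It has the stated factorization by Stickelberger's theorem. We must show that it is explicit.

For a polynomial $f$, let $\mathcal L(f)$ be the coefficient of $(x_1\cdots x_n)^{-1}$ in
\[
 f\cdot\prod_{i=1}^n\ \sum_{k\geq0}g_i^kx_i^{-m(k+1)} .
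\]
The $i$th sum is the inverse of $f_i$, and its $k$th term has degree at most $-m-k$ in $x$. So only terms with $k\leq\deg f$ contribute. After truncating the sums and multiplying by a monomial, Proposition~\ref{prop:closure} shows that $\mathcal L(f)$ is explicit when $f$ is. Let $J$ be the Jacobian determinant of $f_1,\ldots,f_n$, which is explicit by the Leibniz formula. We claim that the trace of multiplication by $f$ is
\begin{equation}\label{eq:trace}
 \Tr(f)=\mathcal L(fJ).
\end{equation}

Both sides are polynomials in the coefficients of the $g_i$. We may therefore take these coefficients to be complex numbers for which all solutions are simple, since this Zariski open condition holds for $g_i=1$. The functional $\mathcal L$ vanishes on multiples of $f_i$, because after cancelling $f_i$ no negative power of $x_i$ remains. Hence $\mathcal L(f)=\sum_z\kappa_zf(z)$ for some constants $\kappa_z$. Fix a solution $z$ and write $f_i=\sum_jA_{ij}(x)(x_j-z_j)$, where $A_{ij}$ equals $\delta_{ij}x_i^{m-1}$ plus terms of degree less than $m-1$. Then $\det A$ takes the value $J(z)$ at $z$ and vanishes at the other solutions. Its part of highest degree is $(x_1\cdots x_n)^{m-1}$, so $\mathcal L(\det A)=1$. Thus $\kappa_z=1/J(z)$, which proves~\eqref{eq:trace}.

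It follows that $\Sigma:=-\sum_{k=1}^r(r!/k)\Tr(h^k)T^k$ is explicit. Newton's identities say that $T^r\chi(b,1/T)\equiv\exp(\Sigma/r!)$ modulo $T^{r+1}$. Equivalently,
\[
 (r!)^{r+1}\,T^r\chi(b,1/T)\equiv\sum_{j=0}^r\frac{r!}{j!}\,(r!)^{r-j}\,\Sigma^j \pmod{T^{r+1}},
\]
and Proposition~\ref{prop:closure} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
Let $S$ be decided with the oracle $(f_w)$, and let $s=N^{\Oh(1)}$ bound the running time and the length of the queries on the inputs $(a,y)$. Encode the strings of length at most $s$ by Boolean vectors of one fixed length. Consider the machine without oracle that receives $(a,y)$ and $s$ triples $(W^{(j)},X^{(j)},Y_j)$. It simulates $s$ steps of the given machine, checks that the $j$th query is the one encoded by $(W^{(j)},X^{(j)})$, and takes $Y_j$ as the answer.

By the proof of the $\NPR$-completeness theorem~\cite{BSS}, acceptance by this machine is equivalent to the solvability, in additional real variables, of a system of quadratic equations with integer coefficients. This system can be written down in time $N^{\Oh(1)}$. We add the equations
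\[
 Y_j=\sum_{|w|\leq s}e_w(W^{(j)})\,f_w(X^{(j)}),\qquad 1\leq j\leq s,
\]
where $e_w$ is the product of factors $W_i$ and $1-W_i$ that equals $1$ at the code of $w$ and $0$ at the other Boolean points. All these equations are explicit. Let $F$ be the sum of the squares of the differences between their two sides.
\end{proof}

\subsection{From explicit polynomials to permanents}

\begin{proof}[Proof of Proposition~\ref{prop:eval}]
We use Valiant's theorem in the following form~\cite{Va1},~\cite[Ch.~2]{B00}. From an arithmetic formula $\phi(Y,Z)$ with constants $0,\pm1$, one can construct in polynomial time a matrix with permanent $\sum_{z\text{ Boolean}}\phi(Y,z)$. Its entries are variables from $Y$ or members of a fixed finite set of rationals.

Write $f_w=\sum_{\alpha,i}\epsilon(w,\alpha,i)\,2^iX^\alpha$, where $\epsilon\in\{0,\pm1\}$ is the product of the sign and the $i$th bit of a coefficient. The advice consists of Boolean circuits of polynomial size for $\epsilon$. If $\CH=\Pb$, the machine constructs them itself. Let $i_k$ and $\alpha_{jk}$ be the $k$th bits of $i$ and $\alpha_j$. Then $f_w(x)$ is the value of
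\[
 \sum_{\alpha,i}\epsilon(w,\alpha,i)\prod_k\big(1-i_k+i_kY_{0k}\big)\prod_{j,k}\big(1-\alpha_{jk}+\alpha_{jk}Y_{jk}\big)
\]
at $Y_{0k}=2^{2^k}$ and $Y_{jk}=x_j^{2^k}$. These numbers are obtained by repeated squaring. Finally, $\epsilon$ is a sum, over all Boolean assignments to the gates of its circuit, of the output value times one factor per gate that checks consistency. So the displayed polynomial has the form required by Valiant's theorem.
\end{proof}

\subsection{Machine constants}\label{sec:constants}

We recall the usual way of removing a fixed tuple $c$ of real constants (see~\cite[Ch.~7]{BCSS}). Let $v$ be a transcendence basis of $\Q(c)$, and let $\theta_1,\ldots,\theta_e$ be a basis of $\Q(c)$ over $\Q(v)$. Suppose that $g\in\Z[c][X]$ is computed from $1$, $c$ and the variables with $s\geq1$ ring operations. Then
\begin{equation}\label{eq:constants}
 g=\frac{g_1\theta_1+\cdots+g_e\theta_e}{g_0},\qquad 0\neq g_0\in\Z[v],\quad g_k\in\Z[v,X],\quad\tau(g_k)=\Oh(s)\text{ for all }k.
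\end{equation}
Indeed, in this representation each ring operation costs a number of operations in $\Z[v,X]$ that depends on $c$ only. Along a computation path of a real machine we keep numerators and denominators separately, so that~\eqref{eq:constants} applies to both.

\begin{proof}[Proof of Proposition~\ref{prop:collapse}]
Run the machine on an $n\times n$ matrix whose entries are algebraically independent over the field generated by its constants. This gives an identity $A=B\cdot\Per_n$ with $B\neq0$, where $A$ and $B$ are computed with $n^{\Oh(1)}$ ring operations. Comparing a suitable coordinate in~\eqref{eq:constants}, we get an identity $A'=B'\cdot\Per_n$ in $\Z[v,X]$, with $B'\neq0$ and $\tau(A'),\tau(B')\leq n^{\Oh(1)}$.

Consider the product of the polynomials $B'(v,X_0+jX)$ over all $0/1$ matrices $X_0$ and all $1\leq j\leq n+1$. It is nonzero and has degree $2^{n^{\Oh(1)}}$. So it is nonzero at some integer point $(v^*,X^*)$ with $n^{\Oh(1)}$ bits. Its value there has $2^{n^{\Oh(1)}}$ bits, and hence is not divisible by some prime $\pi>(n+1)!$ with $n^{\Oh(1)}$ bits. Take $v^*$, $X^*$, $\pi$ and the circuits as advice. Given $X_0$, we compute $\Per_n(X_0+jX^*)$ modulo $\pi$ for $1\leq j\leq n+1$ and interpolate at $j=0$. This yields $\Per_n(X_0)$. By~\cite{Va2}, $\PP\subseteq\Ppoly$.
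\end{proof}

\section{Proof of the Relaxation Theorem}\label{sec:thresholds}

\begin{proof}[Proof of Lemma~\ref{lem:bound}]
Write $h=\sum_jh_j(b)X^j$. The polynomials $\sum_{j\geq k}h_j^2$ are explicit, so binary search on $k$ finds the degree $e$ of $h(b,\cdot)$. By Cauchy's bound, all roots have modulus less than $\rho_+:=1+\sum_jh_j(b)^2/h_e(b)^2$. The same procedure applied to the reversed polynomial gives $1/\rho_-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
We first check that the polynomials in (T1)--(T3) are nonzero. This is clear for $\Lambda$, and (T1) gives $P(a,U,R)\neq0$.

For $U=0$, the solutions of~\eqref{eq:crit} are $x_i=2^i\zeta_i$ with $\zeta_i^{d-1}=1$. The critical values are $(1-d)\sum_i2^{id}\zeta_i$. They are distinct, because two distinct $(d-1)$st roots of unity are at distance more than $4/d$, whereas $2\sum_{j<i}2^{jd}<(4/d)\,2^{id}$. Hence $\Delta(a,0)\neq0$.

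Put $p_0(t):=P(a,u,R-t^2)$. The polynomials $c_1,\ldots,c_D$ are nonzero and do not depend on $E$. So $\Gamma(a,u,R,E)$ vanishes exactly at the finitely many values $E=p_0(z)^2$, where $z$ is a root of some $c_k$. In particular, (T3) makes $p=p_0^2-\varepsilon$ regular.

An oracle machine finds the degree of $P(a,U,T)$ in $U$ by binary search on sums of squares of coefficients. This identifies $\Lambda$ as a member of an explicit family. Three applications of Lemma~\ref{lem:bound} then give $R$, $u$ and $\varepsilon$.

We next claim that
\begin{equation}\label{eq:equiv}
 F(a,\cdot)\text{ has a real zero}\iff P(a,u,\cdot)\text{ has a real root }T\leq R .
\end{equation}
For $s>0$ let $\mu(s):=\min_{x\in\R^n}G_s(x)$. The function $\mu$ is concave, hence continuous, and it is nondecreasing because $F\geq0$. A minimum is a critical value, so $P(a,s,\mu(s))=0$ for all $s>0$.

Suppose that $F(a,x^*)=0$ with $x^*$ real. Then $\mu\leq G_0(x^*)$, and so $\mu(s)$ has a finite limit $\mu_\infty$ as $s\to\infty$. Dividing $P(a,s,\mu(s))$ by the highest power of $s$ in $P(a,s,T)$ and passing to the limit, we get $\Lambda(\mu_\infty)=0$. By (T1), the root $\mu(u)$ of $P(a,u,\cdot)$ satisfies $\mu(u)\leq\mu_\infty<R$.

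Suppose instead that $F(a,\cdot)$ has no real zero. Then it has a positive lower bound on each of the compact sets $\{G_0\leq C\}$, and so $\mu(s)\to\infty$. By (T2), $\mu(s)\neq R$ for all $s\geq u$. Hence $\mu(u)>R$. Again by (T2), every root $T$ of $P(a,u,\cdot)$ is simple, and so it is the value of $G_u$ at a single critical point. If $T$ is real, that point equals its conjugate, and therefore $T\geq\mu(u)>R$. This proves~\eqref{eq:equiv}.

The right-hand side of~\eqref{eq:equiv} says that $p_0$ has a real root. If it has one, then $p_0^2-\varepsilon$ changes sign on $\R$. If it has none, then the minimum of $p_0^2$ on $\R$ is positive and is attained at a root of $c_1$. This minimum is a root of $\Gamma(a,u,R,\cdot)$, so it exceeds $\varepsilon$ by (T3). Thus $p_0^2-\varepsilon$ has no real root.
\end{proof}

\section{Proof of the Sign Theorem}\label{sec:sign}

For a tuple $y=(y_1,\ldots,y_D)$ of nonzero complex numbers we put
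\[
 \Phi(y):=\sum_{i=1}^D\frac{y_i}{|y_i|}.
\]
We first express the number of real roots through such sums of phases. We then approximate these sums by means of signs.

\subsection{Real roots and phases}

Thom's Lemma distinguishes the real roots of a polynomial by the signs of its derivatives (see~\cite{BPR}). The next lemma distinguishes a root from its conjugate by their arguments. Its bound depends on the degree alone.

\begin{lem}\label{lem:angle}
Let $p\in\R[t]$ be monic of degree $D$, and let $z$ be a nonreal root of $p$. For some $1\leq k\leq D$ we have $c_k(z)\neq0$ and
\[
 |\operatorname{Im}c_k(z)|\geq\frac{|c_k(z)|}{6D}.
\]
\end{lem}

\begin{proof}
Write $c_k$ for $c_k(z)$, so that $c_0=0$ and $c_D=1$. Let $\eta:=\bar z-z$ and $\rho:=2D|\eta|$. Choose $j\in\{0,\ldots,D\}$ maximizing $|c_j|\rho^j$. Then $j\geq1$ and $c_j\neq0$. As $p$ is real, Taylor's formula for $c_{j-1}(\bar z)$ gives
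\[
 \overline{c_{j-1}}-c_{j-1}=\sum_{l=0}^{D-j}\binom{j+l}{l+1}c_{j+l}\,\eta^{l+1}.
\]
The term $l=0$ has modulus $j|c_j\eta|$. We have $\binom{j+l}{l+1}\leq j(D/2)^l$ and $|c_{j+l}|\leq|c_j|\rho^{-l}$. So the other terms contribute at most $j|c_j\eta|\sum_{l\geq1}4^{-l}=j|c_j\eta|/3$. Hence
\[
 |\operatorname{Im}c_{j-1}|\geq\frac{|c_j\eta|}{3}=\frac{|c_j|\rho}{6D}\geq\frac{|c_{j-1}|}{6D}.
\]
The first inequality shows that $c_{j-1}\neq0$, so $k:=j-1$ is at least $1$.
\end{proof}

A random product of the $c_k^2$ needs exponentially many random bits. We reduce their number with Nisan's generator~\cite{Ni}, whose properties we recall. For all $n$, $W$ and $\epsilon$ there is a map $\{0,1\}^\sigma\to\{0,1\}^n$, with $\sigma=\Oh(\log n\cdot\log(nW/\epsilon))$, such that any given output bit is computable in time $\sigma^{\Oh(1)}$. For every branching program of width $W$ that reads its $n$ input bits once and in order, the distributions of the final state on uniform and on generated inputs have total variation distance at most~$\epsilon$.

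We take
\[
 r:=360D^3,\qquad n:=Dr,\qquad W:=400D^2r,\qquad\epsilon:=\frac1{100D}.
\]
Then $\sigma=\Oh(\log^2D)$. For a seed $e\in\{0,1\}^\sigma$, denote the output bits by $e_{kl}$, where $1\leq k\leq D$ and $1\leq l\leq r$. Define
\[
 Q_e:=\prod_{k,l}c_k^{2e_{kl}} .
\]

\begin{lem}\label{lem:average}
Let $p\in\R[t]$ be monic and regular, with roots $z_1,\ldots,z_D$. Its number of real roots differs by at most $1/20$ from
\[
 2^{-\sigma}\sum_e\Phi\big(Q_e(z_1),\ldots,Q_e(z_D)\big).
\]
\end{lem}

\begin{proof}
By regularity, the roots are simple and no $Q_e$ vanishes at a root. Fix a root $z$ and put $\omega_k:=c_k(z)^2/|c_k(z)|^2$. The phase of $Q_e(z)$ is $\prod_{k,l}\omega_k^{e_{kl}}$. It equals $1$ if $z$ is real. It remains to show that its mean has modulus at most $5\epsilon=1/(20D)$ if $z$ is not real.

For independent uniform bits the mean is $\prod_k\big(\frac{1+\omega_k}2\big)^r$. Here $\big|\frac{1+\omega_k}2\big|=|\cos\arg c_k(z)|$. By Lemma~\ref{lem:angle}, this mean has modulus at most
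\[
 \Big(1-\frac1{36D^2}\Big)^{r/2}\leq\exp(-5D)\leq\epsilon .
\]
Round each $\omega_k$ to a nearest $W$th root of unity. For any choice of the bits, this changes the product by at most $\pi Dr/W\leq\epsilon$. The rounded product is the final state of a branching program of width $W$. So its mean changes by at most $2\epsilon$ when we pass to generated bits. Undoing the rounding costs another $\epsilon$, and the total is $5\epsilon$.
\end{proof}

\subsection{Sums of phases from symmetric functions}

Let $y_1,\ldots,y_D$ be nonzero complex numbers, forming a multiset invariant under conjugation. We will split them into groups of nearly equal modulus, and divide the sum of each group by that modulus. The moduli come from a Newton polygon, as in Ostrowski's analysis of Graeffe's method~\cite{Os}. The sums come from the tangent form of this method~\cite{MZ}.

Put $M:=1000D^3$. For $I\subseteq\{1,\ldots,D\}$ let $y_I:=\prod_{i\in I}y_i$ and $S_I:=\sum_{i\notin I}y_i$. For $0\leq k\leq D$ define the real numbers
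\[
 \alpha_k:=\sum_{|I|=k}y_I^M,\qquad\beta_k:=\sum_{|I|=k}y_I^MS_I .
\]
They are the coefficients of $X^k$ and of $X^kY$ in
\begin{equation}\label{eq:graeffe}
 \prod_{i=1}^D\big(1+y_iY+y_i^MX\big).
\end{equation}
For $0\leq i<k<l\leq D$ let
\[
 A_{ikl}:=\alpha_k^{2(l-i)}-2^{32D(k-i)(l-k)}\,\alpha_i^{2(l-k)}\alpha_l^{2(k-i)} .
\]
We call $k$ a {\em break} if $A_{ikl}\geq0$ for all $i<k<l$. In particular, $0$ and $D$ are breaks. Since $\alpha_0=1$ and $\alpha_D\neq0$, we have $\alpha_k\neq0$ at every break. For consecutive breaks $j<k$ we put
\[
 \rho_{jk}:=\Big|\frac{\alpha_k}{\alpha_j}\Big|^{\frac1{M(k-j)}},\qquad
 \gamma_{jk}:=\frac1{\rho_{jk}}\Big(\frac{\beta_j}{\alpha_j}-\frac{\beta_k}{\alpha_k}\Big).
\]

\begin{lem}\label{lem:phases}
We have $|\gamma_{jk}|\leq2D$ and $\big|\Phi(y)-\sum\gamma_{jk}\big|\leq3/100$, the sum being over all pairs of consecutive breaks.
\end{lem}

\begin{proof}
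Order the numbers so that $|y_1|\geq\cdots\geq|y_D|$. Logarithms are in base $2$, and $\log0=-\infty$.

\smallskip
{\em The Newton polygon.} Let $x_i:=M\log|y_i|$ and $H(k):=x_1+\cdots+x_k$. The function $H$ is concave on $\{0,\ldots,D\}$. Let $h$ be the least concave majorant of $k\mapsto\log|\alpha_k|$ on this set. For $s\in\R$, the polynomial $\prod_i(1+2^sy_i^MX)$ has coefficients $2^{ks}\alpha_k$, and the logarithm of its Mahler measure is $\sum_i\max(0,x_i+s)=\max_k(H(k)+ks)$. In degree $D$, the Mahler measure and the largest modulus of a coefficient differ by a factor of at most $2^D$. Thus
\[
 \big|\max_k(h(k)+ks)-\max_k(H(k)+ks)\big|\leq D\qquad\text{for all }s\in\R .
\]
A concave function satisfies $h(k)=\inf_s\big(\max_l(h(l)+ls)-ks\big)$. Hence $|h-H|\leq D$, and the slopes $s_k:=h(k)-h(k-1)$ satisfy
\begin{equation}\label{eq:slopes}
 |s_k-x_k|\leq2D .
\end{equation}

We claim that $0<k<D$ is a break if and only if $s_k-s_{k+1}\geq16D$. For $\alpha_k\neq0$, the inequality $A_{ikl}\geq0$ reads
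\begin{equation}\label{eq:corner}
 \frac{\log|\alpha_k|-\log|\alpha_i|}{k-i}-\frac{\log|\alpha_l|-\log|\alpha_k|}{l-k}\geq16D .
\end{equation}
If $s_k-s_{k+1}\geq16D$, then $k$ is a corner of $h$, and so $h(k)=\log|\alpha_k|$. The first quotient in~\eqref{eq:corner} is then at least $s_k$, and the second is at most $s_{k+1}$. So $k$ is a break. Conversely, let $k$ be a break. Let $s^-$ be the least value of the first quotient and $s^+$ the largest value of the second. The function with value $\log|\alpha_k|$ at $k$, slope $s^-$ on the left and slope $s^+$ on the right is a concave majorant. Therefore $h(k)=\log|\alpha_k|$ and $s_k-s_{k+1}\geq s^--s^+\geq16D$. This proves the claim. It also shows that $h(k)=\log|\alpha_k|$ at every break, as this is clear for $0$ and $D$.

\smallskip
{\em Moduli between breaks.} Let $j<k$ be consecutive breaks, and let $j<i\leq k$. The number $M\log\rho_{jk}$ is the mean of $s_{j+1},\ldots,s_k$, and any two of these slopes differ by at most $16D(D-1)$. By~\eqref{eq:slopes}, $|x_i-M\log\rho_{jk}|\leq16D^2$. Since $|2^s-1|\leq|s|$ for $|s|\leq1$, we obtain
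\begin{equation}\label{eq:moduli}
 \Big|\frac{y_i}{\rho_{jk}}-\frac{y_i}{|y_i|}\Big|=\Big|\frac{|y_i|}{\rho_{jk}}-1\Big|\leq\frac{16D^2}M\leq\frac1{50D}.
\end{equation}

\smallskip
{\em Sums at breaks.} Let $0<k<D$ be a break and $I_0:=\{1,\ldots,k\}$. By the claim and~\eqref{eq:slopes}, $x_k-x_{k+1}\geq12D$. Hence $|y_{k+1}/y_k|^{M-1}\leq2^{-11D}$. For a set $I\neq I_0$ of size $k$, put $\lambda_I:=(y_I/y_{I_0})^M$, and let $i$ be the least element of $I_0\setminus I$. Pairing the elements of $I\setminus I_0$ with those of $I_0\setminus I$ gives $|\lambda_I|\leq|y_{k+1}/y_i|^M$. Moreover, $|S_I-S_{I_0}|\leq D|y_i|$. Therefore
\[
 |\lambda_I|\leq2^{-11D}\qquad\text{and}\qquad|\lambda_I|\,|S_I-S_{I_0}|\leq2^{-11D}D\,|y_{k+1}| .
\]
There are at most $2^D$ such sets $I$, and so
\begin{equation}\label{eq:sums}
 \Big|\frac{\beta_k}{\alpha_k}-\sum_{i>k}y_i\Big|
 =\frac{\big|\sum_{I\neq I_0}\lambda_I(S_I-S_{I_0})\big|}{\big|1+\sum_{I\neq I_0}\lambda_I\big|}
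 \leq2D\,2^{-10D}\,|y_{k+1}| .
\end{equation}
For $k=0$ and $k=D$ the left-hand side is zero.

\smallskip
For consecutive breaks $j<k$ we have $|y_{j+1}|\leq2\rho_{jk}$ by~\eqref{eq:moduli}. Combining~\eqref{eq:moduli} and~\eqref{eq:sums},
\[
 \Big|\gamma_{jk}-\sum_{j<i\leq k}\frac{y_i}{|y_i|}\Big|\leq\frac{k-j}{50D}+8D\,2^{-10D}.
\]
This gives $|\gamma_{jk}|\leq2D$. There are at most $D$ pairs, so the errors add up to at most $1/50+8D^2\,2^{-10D}\leq3/100$.
\end{proof}

\subsection{The sign tests}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
For $0\leq j<k\leq D$ and $1\leq\nu\leq200D^2$, put $m:=2M(k-j)$ and
\[
 B_{jk}:=(\beta_j\alpha_k-\beta_k\alpha_j)\,\alpha_j\alpha_k,\qquad
 C_{jk\nu}:=(100D\,B_{jk})^m\alpha_j^2-\nu^m(\alpha_j\alpha_k)^{2m}\alpha_k^2 .
\]
If $j<k$ are consecutive breaks, then $\gamma_{jk}$ has the sign of $B_{jk}$, and $C_{jk\nu}\geq0$ if and only if $100D|\gamma_{jk}|\geq\nu$. Hence
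\[
 \tilde\gamma_{jk}:=\frac{\sgn B_{jk}}{100D}\cdot\#\{\nu\mid C_{jk\nu}\geq0\}
\]
differs from $\gamma_{jk}$ by at most $1/(100D)$.

For each seed $e$, apply these definitions to $y_i:=Q_e(z_i)$, where $z_1,\ldots,z_D$ are the roots of $p_w(b,\cdot)$. Since $D$ is exponential, the seeds have polynomial length and the $Q_e$ are explicit. By Proposition~\ref{prop:norm}, the product~\eqref{eq:graeffe} is an explicit polynomial in $b,X,Y$. Hence all the $A_{ikl}$, $B_{jk}$ and $C_{jk\nu}$, for all seeds, form an explicit family of exponentially many polynomials in $b$. We enumerate them as $(g_{w,i})_{i<L}$, using the zero polynomial for unused indices.

Let $p_w(b,\cdot)$ be regular, with $b$ real. By Lemmas~\ref{lem:average} and~\ref{lem:phases}, its number of real roots differs by at most $\frac1{20}+\frac3{100}+\frac1{100}<\frac12$ from
\begin{equation}\label{eq:count}
 2^{-\sigma}\sum_e\ \sum_{\substack{j<k\\ \text{consecutive breaks}}}\tilde\gamma_{jk}.
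\end{equation}
The breaks and the $\tilde\gamma_{jk}$ depend only on the signs of the $g_{w,i}(b)$. This proves~(1).

Now assume that these signs are explicit. The indicator of ``$k$ is a break'' is a product of explicit zeros and ones, and then so is the indicator of ``$j<k$ are consecutive breaks''. By Proposition~\ref{prop:closure}, the product of~\eqref{eq:count} with $100D\,2^\sigma$ is an explicit integer. There is a real root if and only if this integer exceeds $50D\,2^\sigma$. This proves~(2).
\end{proof}

\section{From real to Boolean inputs}\label{sec:finger}

\subsection{Proof of Proposition~\ref{prop:boolean}}\label{sec:boolean}

Substitute a binary string $w$ for $a$ in the polynomial of Lemma~\ref{lem:normal}. This gives an explicit family $F_w(x)$ without real parameters, to which we apply~\S\ref{sec:relax}. If $R$ and $u$ are integers with exponentially many bits, then the polynomials in (T1)--(T3) have integer coefficients with exponentially many bits. By Cauchy's bound, we can therefore choose polynomials $\ell_1,\ell_2,\ell_3$ in $|w|$, one after another, such that
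\[
 R=2^{2^{\ell_1}},\qquad u=2^{2^{\ell_2}},\qquad\varepsilon=2^{-2^{\ell_3}}
\]
are admissible thresholds.

Let $(g_{w,i})$ be the family that Theorem~\ref{thm:sign} associates with $p$. After multiplication by a suitable power of $1/\varepsilon$, the numbers $g_{w,i}(u,R,\varepsilon)$ are explicit integers. So their signs are explicit. The claim follows from Theorems~\ref{thm:sign}(2) and~\ref{thm:relax}.\qed

\subsection{Proof of Proposition~\ref{prop:finger}}\label{sec:construct}

Take $F$ from Lemma~\ref{lem:normal}, $p$ from~\S\ref{sec:relax}, and $g_0,\ldots,g_{L-1}$ from Theorem~\ref{thm:sign}. Given $a\in\R^N$, compute admissible thresholds and put $b:=(a,u,R,\varepsilon)$. By Theorems~\ref{thm:relax} and~\ref{thm:sign}(1), the signs of the $g_i(b)$ determine whether $a\in\exists S$.

A single vanishing factor would hide the sign of a product, so we introduce one more threshold. Lemma~\ref{lem:bound}, applied to $\prod_i(X-g_i)$, gives a number $\delta>0$ smaller than every nonzero $|g_i(b)|$. At the point $b$, the Gabrielov-Vorobjov rewriting is then exact:
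\[
 g_i=0\iff|g_i|\leq\delta,\qquad g_i>0\iff g_i\geq\delta,\qquad g_i<0\iff g_i\leq-\delta .
\]
Regard $\delta$ as a further variable, and let $h_0,\ldots,h_{2L-1}$ be the polynomials $g_i\pm\delta$. Let $\Omega\subseteq\R^{N+4}$ be the set where no $h_i$ vanishes. For $\xi\in\Omega$ put
\[
 v(\xi):=\sum_{i\,:\,h_i(\xi)<0}X^i\in\F_2[X].
\]
The point $(b,\delta)$ lies in $\Omega$, and $v(b,\delta)$ determines whether $a\in\exists S$.

We compress $v$ by reduction modulo a polynomial, as in~\cite{Ra}. Let $q\in\F_2[X]$ have degree $\lambda=N^{\Oh(1)}$. For $j<\lambda$, let $H_{q,j}$ be the product of those $h_i$ for which $X^j$ occurs in $X^i\bmod q$. This condition is decided in polynomial time by repeated squaring, so the $H_{q,j}$ are explicit. The monomial $X^j$ occurs in $v(\xi)\bmod q$ if and only if $H_{q,j}(\xi)<0$. Hence an oracle machine computes $v(\xi)\bmod q$ with $\lambda$ queries.

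Call $q$ {\em good} if reduction modulo $q$ is injective on $v(\Omega)$. By Warren's theorem~\cite{Wa}, $s$ polynomials of degree at most $d'$ in $k$ variables take at most $(\Oh(sd'))^k$ sign vectors without zeros. So $|v(\Omega)|\leq2^{N^{\Oh(1)}}$. The nonzero differences of elements of $v(\Omega)$ have altogether at most $2L|v(\Omega)|^2$ irreducible factors. There are at least $2^{\lambda-1}/\lambda$ irreducible polynomials of degree $\lambda$. Hence we can fix a polynomial $\lambda=\lambda(N)$ such that a good $q$ of degree $\lambda$ exists.

A polynomial $q$ fails to be good if and only if there are $\xi,\xi'\in\Omega$ and an index $i$ with
\[
 h_i(\xi)h_i(\xi')<0\qquad\text{and}\qquad v(\xi)\equiv v(\xi')\pmod q .
\]
Given $\xi$, $\xi'$ and the bits of $i$, an oracle machine checks this in polynomial time; it tests membership in $\Omega$ by evaluating $\prod_ih_i$. By Proposition~\ref{prop:boolean}, the set of pairs $(1^N,q)$ with $q$ good belongs to $\CH$. So the bits of the lexicographically first good polynomial $q_N$ of degree $\lambda$ can be obtained from the oracle. The string
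\[
 \varphi(a):=v(b,\delta)\bmod q_N
\]
has the required properties.\qed

\section{Closed problems}\label{sec:closed}

We examine a computation at a generic point of a hypersurface of exponential degree. This is a standard technique; see for instance~\cite{CSS}. We choose the hypersurface so that a Zariski dense set of vertical lines meets it in integer points only.

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
The problem
\[
 A:=\big\{(b_1,\ldots,b_n,y)\ \big|\ n\geq1,\ b_1,\ldots,b_n>0,\ y>\sqrt{b_1}+\cdots+\sqrt{b_n}\,\big\}
\]
belongs to $\NPR$. Suppose that a real machine with constants $c$ reduces it in polynomial time to a closed problem $S$. Choose positive $u_1,\ldots,u_n$ algebraically independent over $\Q(c)$, and run the machine on
\[
 \xi:=(u_1^2,\ldots,u_n^2,\,u_1+\cdots+u_n).
\]
This point lies in the closure of $A$ but not in $A$.

Assume that the numerator of every quantity tested in this run is either the zero polynomial or nonzero at $\xi$. Then all inputs near $\xi$ follow the same path, and the reduction is continuous there. As $S$ is closed, $\xi$ is mapped into $S$, a contradiction. So there is a nonzero $g\in\Z[c][b,y]$, computed with $n^{\Oh(1)}$ ring operations, such that $g(\xi)=0$.

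By algebraic independence, $g(U_1^2,\ldots,U_n^2,\sum_iU_i)$ is the zero polynomial. The same then holds for a nonzero coordinate $g_k\in\Z[v,b,y]$, $k\geq1$, in~\eqref{eq:constants}. Changing the signs of the variables, we obtain
\[
 g_k(v,U_1^2,\ldots,U_n^2,\pm U_1\pm\cdots\pm U_n)=0
\]
for all choices of signs. Now specialize $v$ and $U$ to integers such that $f(Y):=g_k(v,U_1^2,\ldots,U_n^2,Y)$ is nonzero and the $2^n$ signed sums are distinct. This only requires avoiding the zeros of a nonzero polynomial of degree $2^{n^{\Oh(1)}}$, so integers with $n^{\Oh(1)}$ bits suffice. Then $f$ has at least $2^n$ integer roots and $\tau(f)=n^{\Oh(1)}$. This contradicts the $\tau$-conjecture.

Finally, if $\PR=\NPR$, then the closed problem $\{0\}\subseteq\R$ is $\NPR$-hard.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

\noindent{\bf (1)} Valiant's original conjecture allows circuits with arbitrary constants, which may vary with $n$. For this form we only obtain Theorem~\ref{thm:main}(iii), which assumes the generalized Riemann hypothesis and has a nonuniform conclusion. The hypothesis is used solely to collapse the counting hierarchy.
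\medskip

\noindent{\bf (2)} Theorem~\ref{thm:main} is an implication between conjectures, and it does not give a reduction to the permanent. The unconditional Theorem~\ref{thm:exists} needs an oracle whose coefficients lie several levels up in the counting hierarchy.

\begin{question}
Can every problem in $\NPR$ be decided in polynomial time by a real machine with an oracle for the permanent of real matrices?
\end{question}

\noindent{\bf (3)} We do not know whether $\PR=\NPR$ makes the permanent easy to evaluate. By Theorem~\ref{thm:closed} it refutes the $\tau$-conjecture, as an easy permanent would. But the argument produces only a multiple of the polynomial one wants, and this multiple may have exponential degree.

\end{document}
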